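\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{mydef}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\def\bu{\boldsymbol{u}}
\def\Mc{M_{\rm Ch}}
\def\Ms{M_{\rm sh}}
\def\cV{\mathcal{V}}
\def\hV{\hat{\mathcal{V}}}
\def\cH{\mathcal{H}}
\def\hs{\hat\sigma}
\def\hr{\hat\rho}
\def\hn{\hat\nu}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Universality of Goldreich-Weber Profiles in the Expansion and Collapse of Radial Mass-Critical Stars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the asymptotic behavior of radial solutions of the Euler-Poisson and Navier-Stokes-Poisson systems with pressure $p=\rho^{4/3}$ and zero bulk viscosity. The solutions are not assumed to be close to any special solution, and their mass may be as large as about $17.6$ times the Chandrasekhar mass. We prove that a global solution splits into a linearly expanding envelope and a core. The core is empty, or approaches a rescaled Lane-Emden star, or converges to a self-similar Goldreich-Weber star. With viscosity proportional to the density, this holds for every global solution with bounded density. Without viscosity it holds unless a core stays gravitationally bound forever. We also prove that the same two profiles describe every complete inviscid collapse with bounded energy, and every classical collapse at the self-similar rate that forms a point mass. In particular, the collapsed mass is the Chandrasekhar mass or the mass of a Goldreich-Weber profile.
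\end{abstract}

\section{Introduction}
A gaseous star occupying a moving region $\Omega(t)\subset\mathbb R^3$ is governed, in suitable units, by
\begin{equation}\label{nsp}
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho\bu)=0&\text{in }\Omega(t),\\
\partial_t(\rho\bu)+\operatorname{div}(\rho\bu\otimes\bu)+\nabla p=\operatorname{div}T-\rho\nabla\Phi&\text{in }\Omega(t),\\
\Delta\Phi=\rho\ \text{ in }\mathbb R^3,\qquad \Phi\to0\text{ at infinity}.
\end{cases}
\end{equation}
The boundary moves with the gas and satisfies $(pI-T)\boldsymbol n=0$. Throughout the paper
\begin{equation}\label{law}
p=\rho^{4/3},\qquad T=\mu\rho^\alpha\Big(\nabla\bu+\nabla\bu^T-\frac23(\operatorname{div}\bu)I\Big),\qquad \mu\ge0,\quad \alpha>0 .
\end{equation}
The case $\mu=0$ is the Euler-Poisson system.

The exponent $4/3$ is mass critical. The static Lane-Emden (LE) stars come in all sizes and share one mass, the Chandrasekhar mass $\Mc$ \cite{Chan}. The system also has the homologous solutions of Goldreich and Weber (GW) \cite{GW,Makino,FL}, whose radius obeys a Kepler equation. They expand linearly, expand like $t^{2/3}$, or collapse. Their viscous stress vanishes, so they solve \eqref{nsp} for every $\mu$. The profiles with the rate $|t|^{2/3}$ exist only in a narrow range of masses, which according to the numerical computation in \cite{GW} extends from $\Mc$ to about $1.045\,\Mc$. This is the basis of the picture of a supernova in which a homologous inner core, of nearly the Chandrasekhar mass, collapses first and leaves the rest of the star behind \cite{GW,Yahil}.

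Rigorous results on these solutions are mostly perturbative. For the Euler-Poisson system, stability of expanding GW stars was proved by Had\v zi\'c and Jang \cite{HJ} under radial perturbations and by Had\v zi\'c, Jang and Lam \cite{HJL} without symmetry. Liu \cite{Liu} treated constant viscosity. Cao \cite{Cao}, whose paper is our starting point, proved radial stability of linearly expanding GW stars for \eqref{law} with $0<\alpha\le\frac23$. For large data, lower bounds on the growth of the support are known \cite{DLYY,CCL}, and global radial classical solutions have been constructed for certain viscosities and adiabatic exponents above $4/3$ \cite{WZZ}. Collapsing solutions have been constructed for exponents below $4/3$ \cite{GHJ,GHJS}. Chen and Lin \cite{CL} recently constructed white dwarfs, with Chandrasekhar's exact pressure law, that collapse completely with a GW profile.

These results leave open whether a star that starts far from the GW family has anything to do with it. We show that for radial motion it does. Theorem \ref{T1} resolves a global solution into a linearly expanding envelope and at most one LE or GW core. Theorem \ref{T2} shows that a collapsing core must have one of the same two profiles. To our knowledge these are the first classification results of this kind for mass-critical stars with large data.

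Several ideas come from elsewhere. The use of a monotone energy in self-similar variables goes back to Sundman's work on total collisions \cite{Sundman} and, for blow-up at the self-similar rate, to Giga and Kohn \cite{GK}. For related functionals for the Euler-Poisson system see \cite{DR}. Our statement on collapse with minimal mass is an analogue of Merle's theorem \cite{Merle}. The pointwise density estimates follow the method of Kazhikhov and Shelukhin \cite{KS}, and the first order form of the Lane-Emden equation is the classical homology reduction \cite{Chan}.

\section{Lagrangian formulation and main results}
\subsection{Lagrangian formulation}
For a radial flow let $m=\int_0^r\rho s^2ds\in[0,M]$ be the enclosed mass per unit solid angle, and let $r(t,m)$ be the radius of the shell $m$. Put
\[
u=r_t,\qquad \rho=\frac1{r^2r_m},\qquad q=\rho r^3=\frac r{r_m},\qquad S=u_r-\frac ur=-\partial_t\log q .
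\]
The quantity $q$ is invariant under dilations, and $\partial_m\log r=1/q$. The radial component of $T$ is $\sigma=\nu\rho^\alpha S$ with $\nu=\frac43\mu$, and that of $\operatorname{div}T$ is $r^{-3}(r^3\sigma)_r$. Hence \eqref{nsp} becomes
\begin{equation}\label{lag}
r_{tt}+r^2p_m+\frac m{r^2}=\frac1r(r^3\sigma)_m,\qquad r|_{m=0}=0,\qquad (p-\sigma)|_{m=M}=0 .
\end{equation}
Integrals without limits are taken over $(0,M)$ with respect to $m$. The internal energy and the total potential energy inside the shell $m$ are
\[
U_m=\int_0^m\frac{3q^{1/3}}{r}dm',\qquad \cV_m=\int_0^m\frac{3q^{1/3}-m'}{r}dm' .
\]
We write $U=U_M$ and $\cV=\cV_M$. The energy and the dissipation are
\[
E=\frac12\int u^2+\cV,\qquad D=\nu\int\rho^{\alpha-1}S^2 .
\]

\begin{mydef}\label{def}
Let $\mathcal T=[1,\infty)$ or $\mathcal T=[t_0,0)$. A \emph{solution} on $\mathcal T$ is a continuous function $r$ on $\mathcal T\times[0,M]$ with $r(t,0)=0$, locally Lipschitz with $r_m>0$ for $0<m<M$, which has the following properties.
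\begin{enumerate}
\item $\rho$ and $u$ are bounded on compact time intervals. If $\nu>0$, then $S=-\partial_t\log q$ is a function and $D\in L^1_{\rm loc}$.
\item For every Lipschitz $\phi(m)$ and every continuous, piecewise $C^1$ function $G(t,r)$ with $|G|+|G_t|+r|G_r|\le Cr^2$ on compact sets,
\begin{equation}\label{weak}
\frac d{dt}\int\phi\frac G{r^2}u=\int\phi'G(p-\sigma)+\int\phi\Big[\frac{G_t}{r^2}u+\Big(\frac G{r^2}\Big)_ru^2+\frac{G_rq^{1/3}}{r^3}-\frac{mG}{r^4}-r\Big(\frac G{r^3}\Big)_r\frac\sigma\rho\Big]
\end{equation}
in the sense of distributions.
\item $E'+D\le0$ in the sense of distributions.
\end{enumerate}
The solution is \emph{classical} if in addition $r\in C^3$ for $0<m<M$, and $p-\sigma\to0$ as $m\to M$, locally uniformly in time.
\end{mydef}

Identity \eqref{weak} is \eqref{lag} multiplied by $\phi G/r^2$ and integrated by parts. The class contains smooth solutions with a physical vacuum boundary and, when $\nu=0$, solutions with shocks. By Lebesgue differentiation, $\phi$ may be the indicator of an interval, for almost every choice of its interior endpoints. Statements about $E$, $U$ and $\cV$ are understood for almost every time. Taking $\phi=1$ and $G=r^3$ gives
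\begin{equation}\label{vir}
I''=\int u^2+\cV=\frac12\int u^2+E,\qquad I=\frac12\int r^2 .
\end{equation}

\subsection{Goldreich-Weber solutions}
The LE star has density $w^3$, where $4(w''+\frac2rw')=-w^3$, $w(0)=1$, $w'(0)=0$, up to the first zero of $w$. This zero is simple, and the mass is $\Mc\approx16.15$ \cite{Chan}. Let $r_L(m)$ be the radius of the shell $m$ in this star, $q_L=r_L/r_L'$ and $z_L=q_L^{4/3}$. Since $r^4p_m=(q^{4/3})_m-4q^{1/3}$, the static form of \eqref{lag} reads
\begin{equation}\label{zL}
z_L'=4z_L^{1/4}-m,\qquad z_L>0\text{ on }(0,\Mc),\qquad z_L(0)=z_L(\Mc)=0 .
\end{equation}

A \emph{GW profile} is a solution of
\begin{equation}\label{gw}
4\Big(w''+\frac2yw'\Big)=\frac23-w^3
\end{equation}
with $w'(0)=0$, $w>0$ on $[0,Y)$ and $w(Y)=0$. Its mass is $\int_0^Yw^3y^2dy$. If $y_w(m)$ is the radius enclosing the mass $m$, then $r=|t|^{2/3}y_w(m)$ solves \eqref{lag}. It is the self-similar expanding GW star for $t>0$ and a collapsing GW star for $t<0$.

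\subsection{Main results}
Set
\[
\Ms=64\sqrt2\,\pi\approx17.6\,\Mc .
\]
We consider two types of behavior of a core $0\le m<m_0$, as $t\to\infty$ or as $t\to0^-$. In both, the convergence is locally uniform on $[0,m_0)$.
\begin{itemize}
\item[(LE)] $m_0=\Mc$, and $r(t,m)/\lambda(t)\to r_L(m)$ for some positive $\lambda(t)=o(|t|^{2/3})$.
\item[(GW)] $m_0>\Mc$, and $r(t,m)/|t|^{2/3}\to y_w(m)$ for a GW profile $w$ of mass $m_0$.
\end{itemize}

\begin{theorem}[Expansion]\label{T1}
Let $r$ be a solution on $[1,\infty)$. Assume that either
\begin{enumerate}
\item[\rm(i)] $\nu>0$, $\alpha=1$ and $\sup_{t,m}\rho<\infty$, or
\item[\rm(ii)] $\nu=0$ and $\limsup_{t\to\infty}\cV(t)\ge0$.
\end{enumerate}
Then there are $m_0\in[0,M]$ and a nondecreasing $u_\infty\in L^2(0,M)$, zero on $(0,m_0)$ and positive on $(m_0,M)$, such that
\begin{equation}\label{env}
\|r(t,\cdot)-t\,u_\infty\|_{L^2(0,M)}\le Ct^{2/3}.
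\end{equation}
If $m_0=0$, then $U(t)\le C/t$. If $0<m_0<\Ms$, then {\rm(LE)} or {\rm(GW)} holds as $t\to\infty$.
\end{theorem}

Thus for $M<\Ms$ there are exactly three final states. Each occurs, for the linearly expanding GW stars, the LE stars and the self-similar GW stars respectively. If $\nu=0$ and (ii) fails, then Lemma \ref{Lcal} shows that $M>\Mc$ and $r(t,\Mc)$ is bounded, so a core remains bound forever.

\begin{theorem}[Collapse]\label{T2}
Let $r$ be a solution on $[t_0,0)$. Assume that either
\begin{enumerate}
\item[\rm(i)] $\nu=0$, $\inf E>-\infty$ and $I(t)\to0$ as $t\to0^-$, in which case we set $m_0=M$; or
\item[\rm(ii)] $r$ is classical and $|u|\le C_0|t|^{-1/3}$; if $\nu>0$, also $0<\alpha<\frac56$ and $|S|\le C_0|t|^{-1}$. In this case we set $m_0=\sup\{m:r(0^-,m)=0\}$.
\end{enumerate}
If $0<m_0<\Ms$, then {\rm(LE)} or {\rm(GW)} holds as $t\to0^-$. If {\rm(i)} holds, $M=\Mc$ and $E$ is constant, then $r=c|t|\,r_L(m)$ for some $c>0$.
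\end{theorem}

In (i) no rate is assumed. Below $\Ms$, an inviscid star with bounded energy can therefore collapse as a whole only if its mass is $\Mc$ or the mass of a GW profile. In (ii) the total mass is arbitrary, and $m_0$ is the point mass that forms at the center. The bounds in (ii) hold for all collapsing GW stars.

The proofs have two parts. First we show that the velocity of the core tends to zero, on average, in self-similar variables. For expansion the usual energy in these variables is useless, because the envelope drives it to $-\infty$. We replace it by a functional that measures the velocity relative to a field equal to $2r/3t$ in the core and close to $r/t$ far away. This functional is monotone, and it is bounded below unless $\cV$ stays negative. Second, we identify the limits. The multiplier $G=r^4$ shows that the time average of $q^{4/3}$ in a concentrating core is a subsolution of \eqref{zL}, so at most the mass $\Mc$ can concentrate. Comparing it with the multiplier $G=r^3$ rules out oscillations of the density. This is an elementary form of compensated compactness, and it needs no derivative estimates.

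\begin{rmk}[The restriction on the mass]
Equation \eqref{gw} may also have positive solutions on an interval $0<y_1<y<y_2$ that vanish at both ends. We call them shells. The bound $m_0<\Ms$ serves only to exclude shells. For larger $m_0$, Steps 1--4 in Section \ref{S4} still show that every limit consists of a GW profile, a point mass $\Mc$ or a vacuum at the center, possibly surrounded by shells.
\end{rmk}

\begin{rmk}[The viscosity exponent]
In self-similar variables the viscosity is $\nu|t|^{5/3-2\alpha}$. It decays during collapse if $\alpha<\frac56$, which includes the range in \cite{Cao}, and during expansion if $\alpha>\frac56$. In Theorem \ref{T1} we take $\alpha=1$ because $r^3\sigma=-\nu q_t$ is then an exact time derivative.
\end{rmk}

\begin{rmk}[What is not proved]
The theorems describe given solutions and make no assertion of existence. We do not decide whether inviscid stars can keep a bound core forever, or whether a partial collapse can violate the bounds in Theorem \ref{T2}(ii).
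\end{rmk}

\subsection{Self-similar variables}
Let $b=\frac13$ if $t>0$ and $b=-\frac13$ if $t<0$. Put
\[
\tau=3b\log|t|,\qquad r=|t|^{2/3}y,\qquad v=y_\tau,\qquad\text{so that}\quad u=|t|^{-1/3}(v+2by).
\]
In both cases we study $\tau\to\infty$. The function $q=y/y_m$ is unchanged. Hats denote quantities computed from $y$ and $\tau$, with viscosity $\hn=\nu|t|^{5/3-2\alpha}$. Thus $\hr=q/y^3$, $\hat p=q^{4/3}/y^4$, $\hat S=|t|S$, $\hs=\hn\hr^\alpha\hat S$, $\hV=|t|^{2/3}\cV$ and $\hat D=|t|^{5/3}D$. Applying \eqref{weak} to $|t|^{5/3}G(y)$ gives
\begin{equation}\label{W}
\begin{aligned}
\frac d{d\tau}\int\phi\frac G{y^2}v={}&\int\phi'G(\hat p-\hs)+\int\phi\Big[\Big(\frac G{y^2}\Big)'v^2+\frac G{y^2}\Big(\frac29y-bv\Big)\Big]\\
&+\int\phi\Big[\frac{G'q^{1/3}}{y^3}-\frac{mG}{y^4}-y\Big(\frac G{y^3}\Big)'\frac{\hs}{\hr}\Big].
\end{aligned}
\end{equation}
Define
\[
N=\frac12\int y^2,\qquad \cH_0=\int\Big(\frac12v^2-\frac19y^2\Big)+\hV .
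\]
Expanding the kinetic energy, and taking $\phi=1$, $G=y^3$ in \eqref{W}, we find
\begin{equation}\label{N}
|t|^{2/3}E=\cH_0+2bN'+\frac23N,\qquad N''+bN'=\int v^2+\frac49N+\hV .
\end{equation}
Differentiating the first identity and using the second yields
\begin{equation}\label{H0}
\cH_0'=-b\int v^2+|t|^{2/3}E_\tau .
\end{equation}
We fix $\chi(\tau)=\frac83\sin^4(\pi\tau)$ on $[0,1]$, extended by zero. It has integral one and satisfies $|\chi'|\le C\chi^{3/4}$. We write $\av F_\tau=\int_{\mathbb R}\chi(\tau'-\tau)F(\tau')d\tau'$.

\section{Estimates for the stationary profiles}
The first lemma contains the radial case of the sharp inequality between internal and gravitational energy; see \cite[Theorem 3.1]{CCL}. We need the form of the remainder. The lemma holds equally for the hatted quantities.

\begin{lem}\label{Lcal}
For $0<m\le\min\{M,\Mc\}$,
\begin{equation}\label{cal}
\cV_m=\frac{z_L(m)}{r(m)}+\int_0^m\frac{\mathfrak d}{r}dm',\qquad \mathfrak d=3q^{1/3}+\frac{z_L}q-4z_L^{1/4}\ge0,
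\end{equation}
and $\mathfrak d$ vanishes only where $q=q_L$. Moreover,
\begin{equation}\label{coer}
\cV_m\ge\big(1-(m/\Mc)^{2/3}\big)U_m,\qquad m^{4/3}\le r(m)\,U_m .
\end{equation}
For every $m\le M$,
\begin{equation}\label{out}
\cV_m\le\cV+\int_m^M\frac{m'}{r}dm'\le \cV+\frac{M^2}{r(m)} .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{zL}, $(z_L/r)_m=(4z_L^{1/4}-m-z_L/q)/r$. Integration gives \eqref{cal}, since $z_L=O(m^{4/3})$ and $r\ge cm^{1/3}$ at a fixed time. The sign of $\mathfrak d$ is the inequality of arithmetic and geometric means. Apply \eqref{cal} to the function $m'\mapsto r(m'/k)$ on $(0,\Mc)$, with $k=\Mc/m$. This gives $k^{4/3}U_m\ge k^2(U_m-\cV_m)$, which is the first bound in \eqref{coer}. The second is H\"older's inequality for $m=\int_0^{r(m)}\rho s^2ds$. Finally, \eqref{out} follows by dropping the internal energy outside the shell $m$.
\end{proof}

\begin{lem}\label{Lcomp}
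Let $z\ge0$ be continuous on $[0,m_1)$ and locally absolutely continuous on $(0,m_1)$. If $z(0)=0$ and $z'\le4z^{1/4}-m$, then $m_1\le\Mc$ and $z\le z_L$.
\end{lem}
\begin{proof}
From $z'\le4z^{1/4}$ we get $z\le(3m)^{4/3}$. For $m<\min\{m_1,\Mc\}$ put $d=(z-z_L)_+$. By concavity, $d'\le z_L^{-3/4}d=(\log r_L)'d$, so $d/r_L$ is nonincreasing. It tends to $0$ as $m\to0$, because $r_L\sim(3m)^{1/3}$. Hence $z\le z_L$. If $m_1>\Mc$, then $z(\Mc)=0$ and $z'<0$ near $\Mc$. This contradicts $z\ge0$.
\end{proof}

For a solution of \eqref{gw} we use
\begin{equation}\label{ham}
H=2w'^2+\frac14w^4-\frac23w,\qquad H'=-\frac8yw'^2 .
\end{equation}
At a zero of $w$ we have $H\ge0$, so $H\ge0$ at all earlier points. Hence $w\ge w_0:=(8/3)^{1/3}$ at every earlier critical point where $w>0$.

\begin{lem}\label{Lshell}
Let $0<y_1<y_2$. Suppose that $w>0$ on $(y_1,y_2)$, that $w(y_1)=w(y_2)=0$, and that
\begin{equation}\label{first}
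4w'=\frac29y-\frac m{y^2},\qquad \frac{dm}{dy}=w^3y^2,\qquad m\ge0 .
\end{equation}
Then $m(y_2)\ge\Ms$.
\end{lem}
\begin{proof}
The function $w$ solves \eqref{gw}. It rises from $0$ to at least $w_0$ and returns to $0$, with $w'^2\ge\frac13w-\frac18w^4$. Therefore
\[
\int_{y_1}^{y_2}w'^2dy\ge2\int_0^{w_0}\Big(\frac w3-\frac{w^4}8\Big)^{1/2}dw=\frac{2w_0^{3/2}}{\sqrt3}\int_0^1\sqrt{s(1-s^3)}\,ds=\frac{2\sqrt2\,\pi}9 .
\]
By \eqref{first}, $0\le w'(y_1)\le y_1/18$. So \eqref{ham} gives
\[
\frac{y_2^2}{162}\ge H(y_1)\ge\frac8{y_2}\cdot\frac{2\sqrt2\,\pi}9,\qquad\text{that is,}\qquad y_2^3\ge288\sqrt2\,\pi .
\]
Since $w'(y_2)\le0$, we conclude that $m(y_2)\ge\frac29y_2^3\ge\Ms$.
\end{proof}

\begin{lem}\label{Lcount}
Every GW profile has mass greater than $\Mc$. At most countably many GW profiles have a given mass $m_0$.
\end{lem}
\begin{proof}
For the solution $y=y_w(m)$, the second identity in \eqref{N} gives $\hV=-\frac49N<0$. By \eqref{cal} its mass exceeds $\Mc$.

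Let $w_c$ be the solution of \eqref{gw} with $w_c(0)=c$ and $w_c'(0)=0$. It depends analytically on $c$, and it can be a profile only if $c\ge w_0$. By \eqref{first}, a profile of mass $m_0$ and radius $Y$ has $\frac29Y^3\le m_0$, with equality exactly when $w'(Y)=0$. In that case $m_0$ determines $Y$ and the Cauchy data at $Y$. So at most one profile of mass $m_0$ has a double zero.

The values of $c$ for which $w_c$ is a profile with a simple zero form an open set. The mass is analytic on this set. It suffices to show that the mass is not identically $m_0$ on a component $(c_1,c_2)$. Suppose that it is, and let $c$ tend to a finite endpoint $c_i$. The radii are bounded, so they converge along a sequence to some $Y$. Then $w_{c_i}\ge0$ on $[0,Y]$, $w_{c_i}(Y)=0$, and the mass on $[0,Y]$ is $m_0$. An earlier zero would be double, and after it $H<0$, which is incompatible with the zero at $Y$. So $w_{c_i}$ is a profile of mass $m_0$. Its zero is double because $c_i$ is not in the open set.

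This cannot happen at both endpoints, so $c_2=\infty$. As $c\to\infty$, the function $c^{-1}w_c(\cdot/c)$ converges in $C^1_{\rm loc}$ to the Lane-Emden function, whose zero is simple. The mass therefore tends to $\Mc$. This contradicts $m_0>\Mc$.
\end{proof}

\section{Limits in self-similar variables}\label{S4}
The following result applies to both signs of $b$.

\begin{prop}\label{P}
Let $r$ be a solution and $0<m_0\le M$. Assume the following as $\tau\to\infty$.
\begin{enumerate}
\item[\rm(H1)] $y(\cdot,m)$ is bounded for each $m<m_0$ and tends to infinity for each $m>m_0$.
\item[\rm(H2)] $\hV\le C$, and $\displaystyle\int_\tau^{\tau+1}\!\!\int\frac{v^2+|\hs|/\hr}{(1+y)^3}\,dm\,d\tau'\to0$.
\item[\rm(H3)] For $a=3,4$ and every $m_1<m_0$,
$\displaystyle\int_0^{m_1}|\av{y^a\hs}_\tau|\,dm\le o(1)\Big(1+\int_0^{m_1}\av{q^{4/3}}_\tau\,dm\Big)$.
\end{enumerate}
If $m_0<\Ms$, then {\rm(LE)} or {\rm(GW)} holds.
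\end{prop}
\begin{proof}
Let $\tau_n\to\infty$, $J_n=[\tau_n,\tau_n+1]$ and $\av\cdot=\av\cdot_{\tau_n}$. We pass to subsequences freely. By (H1) and Helly's theorem, $y(\tau_n,\cdot)$ converges pointwise on $(0,m_0)$ to a nondecreasing function $y_*$. By (H2),
\[
\int_0^{m_1}\sup_{\tau\in J_n}|y(\tau,m)-y(\tau_n,m)|\,dm\to0\qquad\text{for }m_1<m_0 .
\]
Since $y$ is monotone in $m$, it follows that $y(\tau,m)\to y_*(m)$ uniformly for $\tau\in J_n$ at every continuity point of $y_*$. Put $z_n=\av{q^{4/3}}$ and $\theta_n=\av{q^{1/3}}$. Jensen's inequality gives $\theta_n\le z_n^{1/4}$.

\medskip\noindent\emph{Step 1: the averaged pressure.}
Fix $m_1<m_0$. Take $G=y^4$ and $\phi=1_{(0,m)}$ in \eqref{W}, and average in time. By (H1) and (H2), for almost every $m<m_1$,
\[
z_n(m)=\av{y^4\hs}(m)+\int_0^m\Big(4\theta_n-m'+\frac29\av{y^3}\Big)dm'+o(1),
\]
where $o(1)$ is uniform in $m$. Integrating and using (H3), we see that $Z_n=\int_0^{m_1}z_n\,dm$ satisfies $Z_n\le o(1)Z_n+CZ_n^{1/4}+C$. So $Z_n$ is bounded, and $\theta_n$ converges weakly in $L^4(0,m_1)$ to some $\theta$. The same identity then shows that $z_n\to z$ in $L^1(0,m_1)$, and we may assume convergence almost everywhere. After a diagonal argument we have, on $[0,m_0)$,
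\begin{equation}\label{z}
z(m)=\int_0^m\Big(4\theta-m'+\frac29y_*^3\Big)dm'\ge0,\qquad 0\le\theta\le z^{1/4}.
\end{equation}

\medskip\noindent\emph{Step 2: the edge of the core.}
Choose $R>\sup_\tau y(\tau,m_1)$. For $m<m_1$ take $G=\min\{y,R\}^4$ and $\phi=1_{(m,M)}$ in \eqref{W}. We have
\[
\frac G{y^2}\le\frac C{(1+y)^2},\qquad \Big|\Big(\frac G{y^2}\Big)'\Big|+\Big|y\Big(\frac G{y^3}\Big)'\Big|\le\frac C{(1+y)^3}.
\]
So the integrals containing $v$ or $\hs/\hr$ tend to zero after averaging, by (H2). Dropping the nonnegative terms $G'q^{1/3}/y^3$ and $\frac29G/y$, we obtain
\[
z_n(m)\le\av{y^4\hs}(m)+\int_m^Mm'\av{G/y^4}\,dm'+o(1).
\]
Here $G/y^4\le1$, and $G/y^4\to0$ for $m'>m_0$. Hence $z(m)\le M(m_0-m)$. As $m_1$ is arbitrary, $z(m_0^-)=0$.

\medskip\noindent\emph{Step 3: the mass at the center.}
Let $m_c$ be the supremum of the $m<m_0$ with $y_*(m)=0$, and $m_c=0$ if there are none. On $(0,m_c)$, \eqref{z} gives $z'\le4z^{1/4}-m$. By Lemma \ref{Lcomp}, $m_c\le\Mc$, and $z(m_c^-)=0$ if $m_c=\Mc$.

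Suppose that $m_c<\Mc$. If $m_c=M$, let $m'=M$. Otherwise choose $m'\ne m_0$ with $m_c<m'<\min\{M,\Mc\}$; then $y(\tau,m')\ge c>0$ on $J_n$ for large $n$. In both cases (H2) and \eqref{out} give $\hV_{m'}\le C$ on $J_n$. By \eqref{coer}, $\hat U_{m'}\le C$, and so
\begin{equation}\label{low}
y_*(m)\ge cm^{4/3}\qquad\text{for small }m .
\end{equation}
Thus $m_c=\Mc$, or else $m_c=0$ and \eqref{low} holds.

\medskip\noindent\emph{Step 4: the equation for the limit.}
On compact subsets of $(m_c,m_0)$, the function $1/y$ is bounded, and $\sup_{J_n}|1/y-1/y_*|\to0$ almost everywhere. Therefore $\av{q^{4/3}/y}\to z/y_*$ in $L^1$, and $\av{q^{1/3}/y}\to\theta/y_*$ weakly. Taking $G=y^3$ in \eqref{W} and using (H2) and (H3), we find that $z/y_*$ agrees almost everywhere with a locally absolutely continuous function $P$ such that
\[
y_*P'=3\theta-m+\frac29y_*^3 .
\]
On the open set where $z>0$ it follows that $y_*=z/P$ is locally absolutely continuous. Subtracting the last identity from the derivative of \eqref{z} gives
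\begin{equation}\label{dc}
(\log y_*)'=\frac{z'-y_*P'}{z}=\frac\theta z\qquad\text{on }\{z>0\}.
\end{equation}
On the other hand, $\partial_m\av{\log y}=\av{1/q}\ge z_n^{-3/4}$ by Jensen's inequality. For continuity points $m'<m''$ of $y_*$ in $(m_c,m_0)$, Fatou's lemma gives
\[
\int_{m'}^{m''}z^{-3/4}dm\le\log y_*(m'')-\log y_*(m').
\]
Hence $z>0$ almost everywhere in $(m_c,m_0)$, and \eqref{dc} implies $\theta\ge z^{1/4}$. With \eqref{z}, this gives $\theta=z^{1/4}$. On each component $(m_1,m_2)$ of $\{z>0\}\cap(m_c,m_0)$ we have proved
\[
z'=4z^{1/4}-m+\frac29y_*^3,\qquad y_*'=y_*z^{-3/4}.
\]
By Steps 1--3, $z$ vanishes at both ends of the component. Also $y_2=y_*(m_2^-)$ is finite, since otherwise $z'>0$ near $m_2$. Put $y_1=y_*(m_1^+)$ and regard $w=z^{1/4}/y_*$ as a function of $y=y_*\in(y_1,y_2)$. Then $w$ solves \eqref{first} and $w(y_2)=0$.

If $y_1>0$, then $w(y_1)=0$ and the component is a shell. If $y_1=0$, then $m_1=m_c$. In this case $m_c=\Mc$ is impossible: \eqref{first} would give $w\ge c/y$ near $0$, whereas $yw=z^{1/4}\to0$. So $m_c=0$, and \eqref{low} says $m\le Cy^{3/4}$. From \eqref{first} we get in turn $w\le Cy^{-1/4}$, $m\le Cy^{9/4}$ and $w'=O(y^{1/4})$ near $0$. Thus $w$ is a GW profile.

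\medskip\noindent\emph{Step 5: convergence to one GW profile.}
Since $m_0<\Ms$, Lemma \ref{Lshell} excludes shells. Recall that $z>0$ almost everywhere in $(m_c,m_0)$. So either this interval is empty, in which case $m_0=\Mc$ and $y_*=0$, or $y_*=y_w$ for a GW profile of mass $m_0$. In the second case $m_0>\Mc$ by Lemma \ref{Lcount}. The value of $m_0$ therefore decides which case occurs, for all sequences $\tau_n$ at once.

Let $m_0>\Mc$. The curve $\tau\mapsto y(\tau,\cdot)$ is continuous and precompact in $L^1_{\rm loc}(0,m_0)$, so its set of limit points is a connected metric space. This set is countable by Lemma \ref{Lcount}, hence a single point $y_w$. Monotonicity in $m$ and continuity of $y_w$ make the convergence locally uniform. This is (GW).

\medskip\noindent\emph{Step 6: the Lane-Emden case.}
Let $m_0=\Mc$. Then $y(\tau,m)\to0$ for every $m<\Mc$. For $m'<\Mc$, \eqref{cal}, \eqref{out} and (H2) give
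\[
\int_0^{m'}\mathfrak d\,dm\le y(m')\hV_{m'}\le Cy(m')+M\int_{m'}^M\frac{y(m')}{y(m)}\,dm .
\]
The last integrand is at most $1$ and tends to $0$ for $m>\Mc$. So the upper limit of the left side is at most $M(\Mc-m')$. Letting $m'\to\Mc$ shows that $\mathfrak d\to0$ in $L^1_{\rm loc}(0,\Mc)$.

Now $\mathfrak d$ vanishes only at $q=q_L$, tends to infinity as $q\to\infty$, and is comparable to $1/q$ as $q\to0$. On compact subsets of $(0,\Mc)$ we therefore have $|1/q-1/q_L|\le\varepsilon+C_\varepsilon\mathfrak d$ for every $\varepsilon>0$. Hence $\partial_m\log r\to\partial_m\log r_L$ in $L^1_{\rm loc}$. This gives (LE) with $\lambda(t)=r(t,\Mc/2)/r_L(\Mc/2)$. Continuity of $r$ takes care of the exceptional times, and monotonicity gives uniformity near $m=0$.
\end{proof}

\section{Estimates for expanding stars}
In this section $r$ is a solution on $[1,\infty)$, so $b=\frac13$. We assume $\nu=0$ or $\alpha=1$. Then $\hn=\nu e^{-\tau/3}$, $\hs/\hr=\hn\hat S$, $\hat D=\hn\int\hat S^2$ and $y^3\hs=-\hn q_\tau$.

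Let $A=(36M)^{1/3}$ and define
\[
k(y)=\frac13\big(1-(A/y)^{5/2}\big)_+,\qquad \beta=yk,\qquad g=\frac y3-\beta,\qquad \Lambda=-\frac{y^2}9+\frac{\beta^2}2+\frac13\int_0^y\beta\,dy' .
\]
The function $g$ is bounded, and $\Lambda'=(\frac13+\beta')\beta-\frac29y$. For $y>A$ we have $g=\frac13A^{5/2}y^{-3/2}$, and therefore
\begin{equation}\label{Lam}
\Lambda'=-\frac g6+gg'\le-\frac g6\le-\frac{2M}{y^2}.
\end{equation}
Since $\Lambda'$ is integrable, $\Lambda$ is bounded. Our Lyapunov functional is
\[
\cH=\int\Big(\frac12f^2+\Lambda(y)\Big)+\hV,\qquad f=v-\beta(y).
\]

\begin{lem}\label{Llyap}
In the sense of distributions,
\begin{equation}\label{lyap}
\cH'+\frac13\int f^2+M\int\frac ky+\frac12\hat D\le C\hn .
\end{equation}
\end{lem}
\begin{proof}
We have $\cH=\cH_0-\int\beta v+\int\Psi(y)$ with $\Psi'=2\beta\beta'+\frac13\beta$. Taking $\phi=1$ and $G=y^3k$ in \eqref{W} gives
\[
\frac d{d\tau}\int\beta v=\int\Big[\beta'v^2+\beta\Big(\frac29y-\frac v3-\frac m{y^2}\Big)+\frac{(3k+yk')q^{1/3}}y-yk'\hn\hat S\Big].
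\]
Combine this with \eqref{H0} and complete the square:
\[
\cH'\le-\hat D+\int\Big[-\Big(\frac13+\beta'\Big)f^2+\beta\Big(\Lambda'+\frac m{y^2}\Big)-\frac{(3k+yk')q^{1/3}}y+yk'\hn\hat S\Big].
\]
Here $\beta'\ge0$ and $0\le yk'\le1$. By \eqref{Lam}, $\beta(\Lambda'+m/y^2)\le-Mk/y$. The last integral is at most $\frac12\hat D+\frac12M\hn$.
\end{proof}

In particular $\cH+3C\hn$ is nonincreasing. Hence $\cH\le C$ and $\hV\le C$.

\begin{lem}\label{Ldich}
If $\cH$ is not bounded below, then $\limsup_{t\to\infty}\cV<0$.
\end{lem}
\begin{proof}
Let $\zeta(y)$ be smooth and nonincreasing, equal to $1$ for $y\le A/2$ and to $0$ for $y\ge A$. The function $N_\zeta=\int\big(\int_0^ys\zeta(s)ds\big)dm$ is bounded. Take $\phi=1$ and $G=y^3\zeta$ in \eqref{W}. On the support of $\zeta$ we have $v=f$. Also $(y\zeta)'\le1$, $3\zeta+y\zeta'\le3$ and $-m\zeta/y\le-m/y+2M/A$. Hence
\[
N_\zeta''+\frac13N_\zeta'\le\int f^2+\hV+\frac34\hat D+C\le\cH+\frac12\int f^2+\frac34\hat D+C\le\cH-\frac32\cH'+C,
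\]
where the last step uses \eqref{lyap}. All derivatives of $\av{N_\zeta}_\tau$ up to order two are bounded. So
\[
\frac d{d\tau}\av{\cH}_\tau\le\frac23\av\cH_\tau+C_1 .
\]
If $\cH$ is not bounded below, then $\cH\to-\infty$, and $\av\cH_\tau+\frac32C_1$ is negative at some time. From then on it is at most $-ce^{2\tau/3}$. By \eqref{lyap}, $\hV(\tau+1)\le\cH(\tau+1)+C\le\av\cH_\tau+C$. Since $\cV=e^{-2\tau/3}\hV$, the claim follows.
\end{proof}

\begin{lem}\label{Lenv}
If $\cH$ is bounded below, then there are $m_0$ and $u_\infty$ as in Theorem \ref{T1} for which \eqref{env} holds. If $m_0>0$, then {\rm(H1)--(H3)} hold.
\end{lem}
\begin{proof}
By \eqref{lyap}, the quantities $\int f^2$, $\int k/y$ and $\hat D$ are integrable in $\tau$. We have $y_\tau=\frac13y+f-g$ with $g$ bounded. So for almost every $m$ the limit $u_\infty(m)=\lim ye^{-\tau/3}=\lim r/t$ exists, and
\[
y(\tau,m)-e^{\tau/3}u_\infty(m)=-\int_0^\infty(f-g)(\tau+s,m)\,e^{-s/3}ds .
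\]
The right side is bounded in $\tau$ for almost every $m$, and also in $L^2(0,M)$. This proves \eqref{env}. The function $u_\infty$ is nonnegative and nondecreasing. Let $(0,m_0)$ be the largest open interval on which it vanishes. Then (H1) follows from the formula above and the monotonicity of $y$ in $m$. Next,
\[
\int\frac{v^2}{(1+y)^3}\le2\int f^2+\int\frac ky,\qquad \int\frac{|\hs|}{\hr}\le(M\hn\hat D)^{1/2},
\]
which gives (H2).

It remains to prove (H3) when $\nu>0$. Fix $m_1<m_0$ and let $\kappa(\tau)=\|v\|_{L^2(0,m_1)}$, so that $\kappa\in L^2(0,\infty)$. For $m<m_1$ put
\[
X=\hn q+j,\qquad j=\int_0^myv\,dm',\qquad |j|\le M^{1/2}y(m)\kappa .
\]
Identity \eqref{W} with $G=y^3$ and $\phi=1_{(0,m)}$, together with \eqref{out}, gives
\[
X_\tau+\frac13X=\int_0^m\Big(v^2+\frac29y^2\Big)dm'+\hV_m-\frac{q^{4/3}}y\le C+\kappa^2+\frac{M^2-q^{4/3}}y .
\]
Let $\tau$ be so large that $\hn M^{3/2}\le\frac12$. If $X\ge1$, then either $q\ge M^{3/2}$ or $j\ge\frac12$, and in the latter case $1/y\le C\kappa$. Thus $X_\tau+\frac13X\le C(1+\kappa^2)$ whenever $X\ge1$. It follows that $X\le C$, and so $\hn q\le C(1+\kappa)$, uniformly for $m<m_1$.

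For $a=3,4$ we now integrate $y^a\hs=-\hn y^{a-3}q_\tau$ by parts in time. Using $|\chi'|q\le C(1+\chi q^{4/3})$, we obtain
\[
|\av{y^a\hs}_\tau|\le C\hn(\tau)\big(1+\av{q^{4/3}}_\tau\big)+\av{\hn q|v|}_\tau .
\]
The integral of the last term over $(0,m_1)$ is at most $C\av{(1+\kappa)\kappa}_\tau$, which tends to zero.
\end{proof}

The last lemma shows that a viscous star cannot keep a bound core. It uses the original variables.

\begin{lem}\label{Lbound}
If $\nu>0$, $\alpha=1$ and $\sup\rho<\infty$, then $\limsup_{t\to\infty}\cV\ge0$.
\end{lem}
\begin{proof}
The bound on $\rho$ gives $r\ge cm^{1/3}$. So $\cV$ is bounded below, $\int u^2$ is bounded, and $\int_1^\infty D\,dt<\infty$. Suppose that $\cV\le-c<0$ for all large $t$. By \eqref{cal} and \eqref{out}, $M>\Mc$ and
\[
c\le\int_{\Mc}^M\frac mr\,dm\le C(m_1-\Mc)+\frac{M^2}{r(t,m_1)}\qquad\text{for }\Mc<m_1<M .
\]
Fix $m_1>\Mc$ close to $\Mc$. Then $r$ and $q$ are bounded on $(0,m_1)$ for all time. Below, all masses lie in this interval.

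\medskip\noindent\emph{Step 1: a one-sided bound.}
For $m'<m\le m'+\delta$ put $\Delta=\nu(q(m)-q(m'))+\int_{m'}^mru$. This function is uniformly bounded, and the integral in it is at most $C_1\delta^{1/2}$ in absolute value. By \eqref{weak} with $G=r^3$,
\[
\Delta_t=\frac{q^{4/3}}r(m')-\frac{q^{4/3}}r(m)+\int_{m'}^m\Big(u^2+\frac{3q^{1/3}-m''}r\Big)dm''\ge\frac{q(m')^{4/3}-q(m)^{4/3}}{r(m)}-C\delta .
\]
If $\Delta\le-2C_1\delta^{1/2}$, then $q(m')-q(m)\ge C_1\delta^{1/2}/\nu$. For small $\delta$ this implies $\Delta_t\ge c\delta^{2/3}$. Hence there is a time $t(\delta)$ such that, for almost all such pairs $m',m$,
\begin{equation}\label{one}
q(t,m)\ge q(t,m')-C\delta^{1/2}\qquad\text{for }t\ge t(\delta).
\end{equation}

\medskip\noindent\emph{Step 2: long time averages.}
Choose $t_n\to\infty$ and $L_n\to\infty$ with $L_n\int_{t_n}^\infty D\,dt\to0$. Let $[\cdot]_n$ denote the mean over $T_n=[t_n,t_n+L_n]$. Then $\int_{T_n}|S|dt\to0$ in $L^2(0,M)$. Along a subsequence, $q(t,m)/q(t_n,m)\to1$ uniformly on $T_n$ for almost every $m$. By \eqref{weak} with $G=r^2$ and $\phi=1_{(0,m)}$,
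\[
P_n(m):=\Big[\frac{q^{4/3}}{r^2}\Big]_n=\int_0^m\Big[\frac{2q^{1/3}-m'}{r^2}\Big]_ndm'+o(1)\qquad\text{in }L^2(0,m_1).
\]
Indeed, the time derivative contributes $O(1/L_n)$. The viscous terms $\nu\rho r^2S$ and $\nu\int_0^mS/r$ contribute $O([D]_n^{1/2})$, because $1/r$ is bounded in $L^2(0,M)$. The displayed integrand is bounded by $C(m')^{-1/3}$. So along a further subsequence $P_n\to P$ almost everywhere, where $P$ is continuous and $P(0)=0$.

The functions $\Gamma_n=[r^{-2}]_n$ are monotone and satisfy $c\le\Gamma_n\le Cm^{-2/3}$. We may assume that they converge pointwise to some $\Gamma$. For almost every $m$ we then have $q(t,m)\to q_*(m):=(P/\Gamma)^{3/4}$, uniformly on $T_n$. By dominated convergence,
\[
P'=(2q_*^{1/3}-m)\Gamma .
\]
Near an interior zero of $P$ this derivative would be negative, which is impossible because $P\ge0$. So $P>0$ on $(0,m_1)$.

\medskip\noindent\emph{Step 3: conclusion.}
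The function $q_*$ is bounded below on compact subintervals of $(0,m_1)$. Apply \eqref{one} with a small $\delta$, at finitely many points $m'$ where $q$ converges to $q_*$. This bounds $q$ below on each such subinterval, for $t\in T_n$ and large $n$. We may therefore pass to the limit in $\Gamma_n'=-2[r^{-2}q^{-1}]_n$, and obtain $\Gamma'=-2\Gamma/q_*$. Consequently $z=q_*^{4/3}=P/\Gamma$ satisfies $z'=4z^{1/4}-m$ on $(0,m_1)$, with $z(0^+)=0$. Lemma \ref{Lcomp} gives $m_1\le\Mc$, a contradiction.
\end{proof}

\section{Estimates for collapsing stars}
In this section $r$ is a solution on $[t_0,0)$, so $b=-\frac13$ and $|t|=e^{-\tau}$. Since $E$ is nonincreasing, $\hV\le|t|^{2/3}E\le C$.

\begin{lem}\label{Ltotal}
Under assumption {\rm(i)} of Theorem \ref{T2}, {\rm(H1)--(H3)} hold with $m_0=M$.
\end{lem}
\begin{proof}
By \eqref{vir}, $I+Ct^2$ is convex for some $C$. It tends to zero as $t\to0^-$, so $I\le C|t|$. Hence $N=|t|^{-4/3}I\le Ce^{\tau/3}$, and
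\begin{equation}\label{Nrep}
N(\tau)=-\int_0^\infty(N'-N)(\tau+s)\,e^{-s}ds .
\end{equation}
Since $E$ is bounded and monotone, $|t|^{2/3}E_\tau$ is a finite measure. By \eqref{H0}, $\cH_0$ has a limit in $(-\infty,\infty]$. By \eqref{N}, $\cH_0=\frac23(N'-N)+o(1)$. Since $N\ge0$, \eqref{Nrep} shows that the limit is finite, and then that $N$ is bounded. Returning to \eqref{H0}, we conclude that $\int v^2$ is integrable in $\tau$. Finally $y(\tau,m)^2\le2N/(M-m)$. This proves (H1) and (H2), and (H3) is trivial because $\nu=0$.
\end{proof}

\begin{lem}\label{LtypeI}
Under assumption {\rm(ii)} of Theorem \ref{T2}, {\rm(H1)--(H3)} hold if $m_0>0$.
\end{lem}
\begin{proof}
The limit $r_0(m)=r(0^-,m)$ exists. With $B=\frac32C_0$,
\[
|y-r_0(m)e^{2\tau/3}|\le B,\qquad |v|\le C_0+\frac23y .
\]
This gives (H1). Where $y\ge2B$, the quantity $r_0e^{2\tau/3}$ is at least $B$ and at most $\frac32y$. Therefore
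\begin{equation}\label{trans}
\int^\infty\!\!\int_{\{y\ge2B\}}\frac{dm\,d\tau}y<\infty .
\end{equation}

If $\nu>0$, then $|\hat S|\le C_0$, $|\hs|\le C_0\hn\hr^\alpha$, and $\hn$ decays exponentially. By H\"older's inequality,
\begin{equation}\label{visc}
\int\frac{|\hs|/\hr}{(1+y)^3}\le C\hn\int_0^\infty\frac{\hr^\alpha y^2dy}{(1+y)^3}\le C\hn M^\alpha\Big(\int_0^\infty\frac{y^2dy}{(1+y)^{3/(1-\alpha)}}\Big)^{1-\alpha}\le C\hn .
\end{equation}
Where $y$ is bounded we also have $y^a|\hs|\le C\hn y^{a-3\alpha}q^\alpha\le C\hn(1+q^{4/3})$. This gives (H3).

Next take $\phi=1$ and $G=\min\{(y-2B)_+,2B\}$ in \eqref{W}. The quantity $\int Gv/y^2$ is bounded. All terms on the right side other than $G'q^{1/3}/y^3$ are integrable in time, by \eqref{trans} and \eqref{visc}. Hence
\begin{equation}\label{press}
\int^\infty\!\!\int_{\{2B<y<4B\}}q^{1/3}\,dm\,d\tau<\infty .
\end{equation}

Since the solution is classical, $e=\frac12v^2-\frac19y^2+(3q^{1/3}-m)/y$ satisfies
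\[
e_\tau+\big(y^2(\hat p-\hs)v\big)_m=\frac13v^2-\frac{\hs\hat S}{\hr}.
\]
Let $\omega(y)\in[0,1]$ be smooth, equal to $1$ for $y\le2B$ and to $0$ for $y\ge4B$. Then
\[
\frac d{d\tau}\int\omega e=\frac13\int\omega v^2-\int\omega\frac{\hs\hat S}{\hr}+\int\omega'v\Big(e+\frac{\hat p-\hs}{\hr}\Big).
\]
The last two integrals are integrable in time, by \eqref{trans}--\eqref{press}. Moreover $\int\omega e\le C+\hV+M^2/(2B)\le C$. So $\int\omega v^2$ is integrable in time. Together with \eqref{trans} and \eqref{visc}, this gives (H2).
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}
Both proofs use the pseudo-conformal quantity
\[
Q=t\Big(\frac12\int\Big(u-\frac rt\Big)^2+\cV\Big)=tE-I'+\frac It .
\]
By \eqref{vir}, for either sign of $t$,
\begin{equation}\label{pc}
Q'=tE'-\frac12\int\Big(u-\frac rt\Big)^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
We have $\limsup\cV\ge0$, by Lemma \ref{Lbound} in case (i) and by assumption in case (ii). By Lemma \ref{Ldich}, $\cH$ is bounded below. Lemma \ref{Lenv} then gives $m_0$, $u_\infty$ and \eqref{env}. If $0<m_0<\Ms$, the same lemma and Proposition \ref{P} give (LE) or (GW).

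Let $m_0=0$ and $m'=\frac12\min\{M,\Mc\}$. Then $r(t,m')\ge ct$, so \eqref{coer} gives
\[
\cV\ge\cV_{m'}+(U-U_{m'})-\frac{M^2}{r(t,m')}\ge cU-\frac Ct .
\]
By \eqref{pc}, $t\cV\le Q\le C$. Hence $U\le C/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The first assertion follows from Lemmas \ref{Ltotal} and \ref{LtypeI} and Proposition \ref{P}.

Suppose that (i) holds, $M=\Mc$ and $E$ is constant. By \eqref{cal}, $\cV\ge0$. So $\int u^2\le2E$ and $\cV\le E$. Since $I\to0$, it follows that $\|r\|_{L^2}\le C|t|$. Hence $Q\le0$ and $Q\to0$ as $t\to0^-$. By \eqref{pc}, $Q$ is nonincreasing, so $Q\equiv0$. This means that $u=r/t$ and $\cV=0$. By \eqref{cal}, $q=q_L$. Therefore $r=c|t|\,r_L(m)$.
\end{proof}

\end{document}
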